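# The Ginibre point process is not number rigid in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the determinantal process of the Bargmann–Fock projection on $\mathbb C^d$, called the Ginibre or Heisenberg process. We prove that for all sufficiently large $d$ it is equivalent to its reduced Palm measures. Given all points outside a bounded set, the law of the points inside is equivalent to the Poisson law. Thus a translation-invariant determinantal process with a projection kernel need not be number rigid. This answers a question of Ghosh and Krishnapur and a question of Bufetov, Fan and Qiu.

## 1. Introduction

Write $dx$ for Lebesgue measure on $\mathbb C^d$ divided by $\pi^d$. Let $H\subset L^2(dx)$ consist of the functions $f(x)e^{-|x|^2/2}$ with $f$ entire. The projection onto $H$ has kernel
$$K(x,y)=\exp\big(x\cdot\bar y-|x|^2/2-|y|^2/2\big).$$
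Let $X$ be the corresponding determinantal point process (DPP), with law $\mathbb P$ and reduced Palm measures $\mathbb P^x$. These processes form the *Heisenberg family* of Katori and Shirai [KS]. They are translation invariant and hyperuniform. For $d=1$, $X$ is the Ginibre process.

A point process is *number rigid* if, for every bounded Borel set $B$, the points outside $B$ determine the number of points in $B$.

### Previous results

- The Ginibre process on $\mathbb C$ is number rigid (Ghosh–Peres [GP]) and singular to its reduced Palm measures (Osada–Shirai [OS]). Rigidity also holds for the sine process [G] and for weighted Fock spaces on $\mathbb C$ [BQ].
- Ghosh and Krishnapur [GK] showed that a rigid Hermitian DPP must have a projection kernel. They asked whether every translation-invariant projection DPP on Euclidean space is rigid.
- Bergman DPPs are equivalent to their reduced Palm measures on the disc (Holroyd–Soo [HS]), and on any domain with a nonconstant bounded holomorphic function (Bufetov–Fan–Qiu [BFQ]). The authors of [BFQ] asked whether weighted Bergman DPPs on all other domains are rigid.
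- Prediction by *linear* statistics is understood [BDQ, LR], and it fails for $X$ when $d\ge2$. This does not decide rigidity. Gaussian perturbed lattices in dimension at least three have the same small-frequency behaviour as $X$, and they are rigid when the perturbation is small (Peres–Sly [PS]). For non-rigidity of Coulomb gases, see Thoma [T].

### New results

Write $\sim$ for mutual absolute continuity.

**Theorem 1.** *There are absolute constants $d_0$ and $c>0$ such that the following hold for all $d\ge d_0$.*

1. *For every $x\in\mathbb C^d$, we have $\mathbb P^x\sim\mathbb P$ and $\|\mathbb P^x-\mathbb P\|_{TV}\le d^{-c}$.*
2. *For every bounded Borel set $B$, the conditional law of $X\cap B$ given $X\setminus B$ is almost surely equivalent to the law of the Poisson process on $B$.*

*In particular, $X$ is insertion tolerant, deletion tolerant, and not number rigid.*

Both questions above therefore have negative answers. To my knowledge, no translation-invariant projection DPP on Euclidean space was previously known to be non-rigid.

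**Theorem 2.** *For every $d\geq 1$, the measures $\mathbb P^x$, $x\in\mathbb C^d$, are mutually equivalent. They are either all singular to $\mathbb P$ or all equivalent to $\mathbb P$.*

The constant $d_0$ given by the proof is very large. We do not decide which alternative holds for $2\le d<d_0$.

### Method

We reveal the points of $X$ in random order. The unrevealed points form a DPP with a random projection kernel $K_t$, and $|K_t|^2$ defines a reversible Markov chain. While the steps of this chain are spread over many unrevealed points, the observations hardly distinguish $\mathbb P^x$ from $\mathbb P$.

We force this spreading by revealing points slightly faster wherever a local test fails (§3). The main task is to show that this feedback is rarely used. Holomorphy makes the chain a martingale. This gives monotone quantities that keep its steps nondegenerate in many directions (§4), and such steps pass the test (§5).

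The exploration is a controlled version of the sampling algorithm of [HKPV], in the spirit of the kernel martingales of [BQS] and the localization schemes of [CE]. The small exponent in §3 is inspired by the fractional moment method [AM]. Analyticity of conditional kernels, used in §7, is also central in [BFQ].

We use three known facts. For a finite set $Y$, put $H(Y)=\{f\in H:f|_Y=0\}$.

- **(F1)** The reduced Palm measure $\mathbb P^Y$ is the DPP of the projection onto $H(Y)$ [ST].
- **(F2)** Let $g$ be bounded above and below by positive constants, with $g=1$ outside a compact set. Weighting the DPP of a subspace $H'$ by $\prod_{x\in X}g(x)$ and normalizing gives the DPP of $\sqrt g\,H'$ [B].
- **(F3)** $\mathbb P$ is tail trivial [BQS], hence ergodic under translations.

## 2. The exploration

### Parameters

Put $c_1=2^{-16}$, $c_0=c_1/20$ and $C_2=64/c_1$. Let $C_1$ be the absolute constant in (3.1) below. Set
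$$\eta=e^{-4(C_1+1)/c_0},\qquad D=\lceil 1024(1+C_2/\eta)/c_1\rceil,\qquad \kappa=\frac1{100D}.$$
Constants $C$ may depend on these numbers and on nothing else. The dimension $d$ is taken large in terms of them.

Time runs from $t_0=d/2$ to an arbitrary horizon $t_*=2^Jt_0$. It is divided into *blocks* $[T,2T]$ with $T=2^jt_0$, so $T$ is always large. On such a block put
$$q=T^{\kappa-1},\qquad \epsilon=(C_1+1)q,\qquad R=T^{2\kappa},\qquad h=6\log(2T).$$
Finally, put
$$\xi_t=e^{(t-t_0)/2},\qquad L_t=t^2\xi_t,\qquad r(x,y)=\sqrt2\,\big(\operatorname{Re}(y_i-x_i)\big)_{i\le D}\in\mathbb R^D.$$

### Conditional kernels

Fix a large ball $\Lambda\subset\mathbb C^d$ and write $|\Lambda|=\int_\Lambda dx$. Give the points of $X$ independent mean-one exponential marks. Reveal a point $x$ when $\int_{t_0}^t\chi_u(x)\,du$ reaches its mark. The rates $\chi_t(x)$ depend on the history of revealed points. They lie in $[1,2]$ on $\Lambda$ and vanish elsewhere.

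Let $Y_t$ be the revealed set, and let $g_t=\exp(-\int_{t_0}^t\chi_u\,du)$. By the Campbell formula, a history $(t_i,y_i)_{i\le n}$ up to time $t$ has density
$$\prod_i\chi_{t_i}(y_i)g_{t_i}(y_i)\cdot\det[K(y_i,y_j)]\cdot\mathbb E^{Y_t}\prod_{z\in X}g_t(z).\tag{2.1}$$
Given this history, the unrevealed points have law $\mathbb P^{Y_t}$ weighted by $\prod g_t$. By (F1) and (F2), they form the DPP of $H_t=\sqrt{g_t}\,H(Y_t)$.

Let $K_t$ be the reproducing kernel of $H_t$, and let $\rho_t(x)=K_t(x,x)$, which is positive off $Y_t$. Dividing the analogue of (2.1) for $\mathbb P^x$ by (2.1) shows that
$$M_t(x)=\rho_t(x)/g_t(x)$$
is the likelihood ratio of the history under $\mathbb P^x$ and under $\mathbb P$. It is a bounded $\mathbb P$-martingale on $[t_0,t_*]$.

We often omit $t$ and write spatial arguments as subscripts. Define
$$\mu(dx)=\rho_x\,dx,\qquad \alpha_{xy}=\frac{K_t(x,y)}{\sqrt{\rho_x\rho_y}},\qquad a_{xy}=|\alpha_{xy}|^2\le1,\qquad P(x,dy)=a_{xy}\,\mu(dy).$$
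Then $\alpha$ is a projection kernel on $L^2(\mu)$, and $P$ is a $\mu$-reversible Markov kernel. Put
$$p(x)=\int a_{xy}\,P(x,dy),\qquad V(x)=\xi_t^{-2}\int|r(x,y)|^2P(x,dy).$$

A point is revealed in $dz$ at rate $\chi_z\mu(dz)$. The kernel then changes by $-K_t(x,z)K_t(z,y)/\rho_z$. Between these jumps, differentiating the projection gives
$$\partial_tK_t(x,y)=\int K_t(x,z)\chi_zK_t(z,y)\,dz-\tfrac12(\chi_x+\chi_y)K_t(x,y).\tag{2.2}$$
The integral term exactly compensates the jumps. Hence $c_{xy}=|K_t(x,y)|^2$ has drift
$$\int\chi_z\frac{c_{xz}c_{zy}}{\rho_z}\,dz-(\chi_x+\chi_y)c_{xy}.\tag{2.3}$$

### The feedback rule

Write $\|\nu_+\|$ for the mass of the positive part of a signed measure $\nu$. Define the *score*
$$\mathsf s(z)=\int\Big\|\Big[(1-a_{xz}/\eta)P(z,\cdot)-\eta^{-1}P(x,\cdot)\Big]_+\Big\|\,P(z,dx).$$
On $\Lambda$ we use the rates
$$\chi=1+\epsilon\,\mathsf b,\qquad \mathsf b=\min\{1,(2-\mathsf s/c_0)_+\}.$$
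Thus $\mathsf b=1$ when $\mathsf s\le c_0$, and $\mathsf b=0$ when $\mathsf s\ge2c_0$.

This rule is well defined. For fixed $Y_t$, formula (2.2) shows that the unit vectors $\psi_x=K_t(\cdot,x)/\sqrt{\rho_x}$ are Lipschitz in $\log g$ for the supremum norm, uniformly in $x$. We have $P(x,dy)=|\psi_x(y)|^2dy$ and $a_{xy}=|(\psi_x,\psi_y)_{L^2}|^2$, so $\chi$ is also Lipschitz in $\log g$. The Picard–Lindelöf theorem therefore determines $g_t$ between the finitely many jumps.

### Averages

For a random function $f$ determined by the history up to time $t$, set
$$\langle f\rangle_t=\frac{\xi_t^2}{|\Lambda|}\,\mathbb E\int_\Lambda f\,d\mu_t.$$
Reversibility gives
$$\Big\langle\int_\Lambda f(x,z)P(x,dz)\Big\rangle_t=\Big\langle\int_\Lambda f(z,x)P(x,dz)\Big\rangle_t.\tag{2.4}$$

Let $\mathbb Q$ be the law obtained by choosing $x$ uniformly in $\Lambda$ and then running the exploration under $\mathbb P^x$. Then
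$$\langle f\rangle_t=\mathbb E_{\mathbb Q}[w_tf(x)],\qquad w_t=\xi_t^2g_t(x)=\exp\Big(-\int_{t_0}^t\epsilon\,\mathsf b_u(x)\,du\Big).$$
The weight $w_t$ decreases from $1$, so $\langle1\rangle_t\le1$. For an adapted, absolutely continuous process $Z_u(x)$ with integrable derivative,
$$\langle Z_t\rangle_t-\langle Z_s\rangle_s=\int_s^t\langle\partial_uZ_u-\epsilon\,\mathsf bZ_u\rangle_u\,du.\tag{2.5}$$

**Lemma 3.** *If $\Lambda$ is large enough in terms of $d$ and $t_*$, then for all $t\le t_*$,*
$$\langle P(\cdot,\Lambda^c)\rangle_t\le e^{-t},\qquad\langle V\rangle_t\le2D.$$
*Moreover, almost surely, $\int r(z,y)P(z,dy)=0$ for almost every $z\in\Lambda$.*

*Proof.* Let $v$ be a bounded vector-valued function. Put $\phi(x,y)=|v_x-v_y|^2$ if $x\in\Lambda$ or $y\in\Lambda$, and $\phi=0$ otherwise. By (2.3), the drift of $\iint\phi\,c\,dx\,dy$ is at most
$$\int\chi_z\Big[\iint|v_x-v_y|^2P(z,dx)P(z,dy)-2\int|v_z-v_y|^2P(z,dy)\Big]\mu(dz)\le0.$$
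So its expectation is at most its initial value, where $c_{xy}=e^{-|x-y|^2}$. Truncation and Fatou's lemma extend this bound to linear $v$. Taking $v=1_\Lambda$ and $v=r(0,\cdot)$ gives the two inequalities.

Taking $v_x=x$ shows that $y\mapsto(y_i-z_i)K_t(y,z)$ is square integrable for almost every $z\in\Lambda$. This function then belongs to $H_t$ and vanishes at $z$. The reproducing property gives $\int(y_i-z_i)|K_t(y,z)|^2dy=0$. ∎

From now on $\Lambda$ is as in Lemma 3.

## 3. The feedback keeps the chain spread out

**Proposition 4.** *For all $t\le t_*$, we have $\langle p\rangle_t\le2e^{-t^\kappa}$.*

*Proof.* Put $A_q(z)=\int_\Lambda a_{zy}^q\,P(z,dy)$ and
$$\Psi=\int_\Lambda A_q\,d\mu=\iint_{\Lambda^2}\frac{|K_t(x,y)|^{2+2q}}{(\rho_x\rho_y)^q}\,dx\,dy.$$
For $x,y,z\in\Lambda$ write
$$m=\min(a_{xz},a_{zy}),\qquad n=\min\{m,\max(a_{xy},a_{xz}a_{zy})\}.$$
Put $S(z)=\iint_{\Lambda^2}n^q\,P(z,dx)P(z,dy)$, so that $S\le A_q$.

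*Step 1.* We show that, for any rates $\chi\le2$ and any $q\le1$,
$$\operatorname{drift}\Psi\le C_1q\Psi+\int\chi_z\,[S(z)-2A_q(z)]\,\mu(dz).\tag{3.1}$$

Write $\alpha=\alpha_{xy}$, $\zeta=\alpha_{xz}\alpha_{zy}$ and $\nu=(1-a_{xz})(1-a_{zy})$. After $z$ is revealed, $a_{xy}$ becomes $|\alpha-\zeta|^2/\nu$, which is therefore at most $1$. By (2.2) and the jump rule, after discarding a nonpositive term,
$$\operatorname{drift}\Psi\le-2\int\chi A_q\,d\mu+\iiint_{\Lambda^3}\chi_z(\mathcal R_1+\mathcal R_2)\,d\mu^{\otimes3},$$
where
$$\mathcal R_1=|\alpha-\zeta|^{2+2q}-|\alpha|^{2+2q}+(2+2q)|\alpha|^{2q}\operatorname{Re}(\bar\alpha\zeta),\qquad \mathcal R_2=|\alpha-\zeta|^{2+2q}(\nu^{-q}-1).$$

Taylor's formula gives $\mathcal R_1\le(1+Cq)\,a_{xz}a_{zy}\max(a_{xy},a_{xz}a_{zy})^q$. Also,
$$\max(a_{xy},a_{xz}a_{zy})^q\le n^q+(a_{xy}^q-m^q)_+\le n^q+q\,a_{xy}^{1+q}/m.$$
We have $a_{xz}a_{zy}/m\le a_{xz}+a_{zy}$, whose $\mu(dz)$-integral is $2$. So $\mathcal R_1$ contributes at most $\int\chi S\,d\mu+Cq\Psi$.

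If $a_{xz},a_{zy}\le1/2$, then
$$\mathcal R_2\le Cq\,(a_{xz}+a_{zy})\big(a_{xy}^{1+q}+(a_{xz}a_{zy})^{1+q}\big),$$
which integrates to at most $Cq\Psi$.

If $a_{xz}\ge\max(1/2,a_{zy})$, then $|\alpha-\zeta|^2\le\nu$ gives
$$\mathcal R_2\le q|\alpha-\zeta|^2\log\frac1\nu\le2q|\alpha-\zeta|^2\log\frac1{1-a_{xz}}.$$
Since $\int|\alpha-\zeta|^2\mu(dy)=1-a_{xz}$, the integral in $y$ is at most $q\le4q\,a_{xz}^{1+q}$. This case also contributes at most $Cq\Psi$, and the remaining case is symmetric. All constants in this step are absolute, so (3.1) follows.

*Step 2.* Suppose $\mathsf s(z)\ge c_0$. We show that $S(z)\le(1-\epsilon)A_q(z)$.

Sample $x,y$ independently from $P(z,\cdot)$. The score can be written as
$$\mathsf s(z)=E\Big(1-\frac{a_{xy}+a_{xz}a_{zy}}{\eta\,a_{zy}}\Big)_+.$$
So the event $\mathcal T=\{a_{xy}+a_{xz}a_{zy}\le\eta a_{zy}\}$ has probability at least $c_0$.

The variables $U=1_\Lambda(y)a_{zy}^q$ and $U'=1_\Lambda(x)a_{zx}^q$ are independent and identically distributed, with mean $A=A_q(z)$. Put $\theta=1-\eta^q$. Then $S\le E\min\{U',U(1-\theta1_{\mathcal T})\}$. Hence $G=A-S$ satisfies
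$$G\ge E(U-U')_+\ge E(A-U)_+,\qquad G\ge\theta\,E[U1_{\mathcal T}]\ge\theta(c_0A-G).$$
As $q$ is small, $\theta\ge\frac12q\log(1/\eta)$. Therefore $G\ge\theta c_0A/2\ge\epsilon A$.

*Step 3.* If $\mathsf s(z)\le c_0$, then $\chi_z=1+\epsilon$. So in both cases $\chi(2A_q-S)\ge(1+\epsilon)A_q$. By (3.1), the drift of $\Psi$ is at most $-(1+q)\Psi$. Thus $e^{qt}\langle A_q\rangle_t$ is nonincreasing on each block.

Initially $A_q\le(1+q)^{-d}\le e^{-qt_0}$. When $q$ decreases between blocks, $\langle A_q\rangle^{1/q}$ does not increase, by Hölder's inequality. Hence $\langle A_q\rangle_t\le e^{-qt}\le e^{-t^\kappa}$ throughout. Finally, $p\le A_q+P(\cdot,\Lambda^c)$. ∎

This bound is useful only if the total weight $\langle1\rangle_t$ stays close to $1$. The next two sections prove that it does.

## 4. Displacements of the chain

### Fluctuations are negligible

For a deterministic function $\phi_u(x,y)$ that is $C^1$ in $u$, put
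$$P\phi(x)=\int\phi(x,y)P(x,dy),\qquad \mathcal D\phi(x)=\int\chi_z\Big[\int\phi(x,y)P(z,dy)-\phi(x,z)\Big]P(x,dz).$$
Given a starting time $s$, define
$$N_u[\phi]=P_u\phi_u-P_s\phi_s-\int_s^u(\mathcal D_v\phi_v+P_v\partial_v\phi_v)\,dv.$$

**Lemma 5.** *If $|\phi|\le1$ and $\partial_u\phi$ is bounded, then $\langle N_u[\phi]^2\rangle_u\le C\int_s^u\langle p\rangle_v^{1/2}dv$.*

*Proof.* By (2.3), the process $M(x)P\phi(x)=g(x)^{-1}\int\phi\,c\,dy$ has $\mathbb P$-drift $M(\mathcal D\phi+P\partial_u\phi)$. So $N$ is a bounded $\mathbb Q$-martingale of finite variation.

Under $\mathbb Q$, points are revealed at rate $\chi_z(1-a_{xz})\mu(dz)$. When $z$ is revealed, the jump $j(z)$ of $P\phi(x)$ satisfies
$$(1-a_{xz})j(z)=-2\operatorname{Re}\big(\bar\alpha_{xz}b(z)\big)+a_{xz}\Big(P\phi(x)+\int\phi(x,y)P(z,dy)\Big),$$
where $b(z)=\int\phi(x,y)\alpha_{xy}\alpha_{yz}\,\mu(dy)$.

Since $\alpha$ is a projection kernel, $|b|\le1$ and $\int|b|^2d\mu\le1$. Using $|j|\le2$ when $a_{xz}\ge1/2$, we get
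$$\int j^2d\mu\le C\int(a_{xz}|b(z)|^2+a_{xz}^2)\,\mu(dz)\le C\sqrt{p(x)}.$$
As $w$ decreases, $\mathbb E_{\mathbb Q}[w_uN_u^2]\le C\int_s^u\mathbb E_{\mathbb Q}[w_v\sqrt{p_v}]\,dv$. Apply Cauchy–Schwarz. ∎

### Truncated variances

Let $f_L(\sigma)=\sigma^2$ for $|\sigma|\le L$, and $f_L(\sigma)=2L|\sigma|-L^2$ otherwise. This function is convex in $\sigma$, and concave and nondecreasing in $L$. It satisfies
$$f_L(\sigma+\sigma')-f_L(\sigma)-f_L'(\sigma)\sigma'\ge(1-|\sigma|/L)_+\,f_L(\sigma').\tag{4.1}$$
Indeed, for $|\sigma|<L$, comparing second derivatives bounds the left side below by $f_{L-|\sigma|}(\sigma')$. Concavity in $L$ then gives (4.1).

For a unit vector $e\in\mathbb R^D$, define
$$F^L_t(x,e)=\xi_t^{-2}\int f_L(e\cdot r(x,y))\,P_t(x,dy),\qquad \omega_t=F_t^{L_t}\le V.$$
Put $k_L(x,z)=(1-|e\cdot r(x,z)|/L)_+$. Since $\min(|\sigma|,L)^2\le f_L(\sigma)$,
$$\int(1-k_L(x,z))\,P(x,dz)\le\xi_t\sqrt{F^L_t(x,e)}\,/L.\tag{4.2}$$

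**Lemma 6.** *Let $[s,t]$ lie in a block, with $t-s\le h$. Let $L(u)$ be either $L_u$ or a constant $L\le L_s$, and put $F_u=F_u^{L(u)}$. There is an adapted process $\tilde F_u\ge0$, absolutely continuous on $[s,t]$, such that*
$$\partial_u\tilde F_u(x,e)\ge\int_\Lambda k_{L(u)}(x,z)F_u(z,e)\,P(x,dz)-\tilde F_u(x,e),\tag{4.3}$$
$$\big\langle\sup_e|F_u-\tilde F_u|\big\rangle_u\le T^{-20}.\tag{4.4}$$

*Proof.* Take $\phi_u(x,y)=f_{L(u)}(e\cdot r(x,y))$ and $\tilde F_u=F_u-\xi_u^{-2}N_u[\phi]$. Then $\tilde F_s=F_s$, and
$$\partial_u(\xi_u^2\tilde F_u)=\mathcal D\phi+P\partial_u\phi\ge\mathcal D\phi.$$
We have $r(x,y)=r(x,z)+r(z,y)$, and the last term has mean zero by Lemma 3. By (4.1), the bracket in $\mathcal D\phi$ is at least $k_{L(u)}(x,z)\xi_u^2F_u(z,e)\ge0$. Since $\chi\ge1_\Lambda$, this proves (4.3) and $\tilde F\ge0$.

For (4.4), note that $|\phi|+|\partial_u\phi|\le4L(u)|r|$ and $L(u)\le T^6\xi_s$. Split $\phi$ according to whether $|r|>T^{30}\xi_s$.

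The outer part and its time derivative are bounded by $4T^{-24}|r|^2$. By Lemma 3, (2.4) and the monotonicity of $w$, this part contributes at most $ChT^{-24}$ to (4.4).

The inner part and its time derivative are bounded by $T^{37}\xi_s^2$, and are Lipschitz in $e$ with that constant. Apply Lemma 5 and Proposition 4 at each point of a $T^{-60}$-net of the sphere. The contribution of this part is at most
$$ChT^{-23}+ChT^{60D+37}e^{-T^\kappa/4}.$$
This proves (4.4) for large $T$. ∎

When $L(u)=L_u$, we write $\tilde\omega$ for $\tilde F$.

### The variances vary slowly

Fix $e$ and let $\gamma(\sigma)=\sigma/(1+\sigma)$. Define
$$\Delta_e(x,z)=\gamma(\omega(z,e))-\gamma(\omega(x,e)),\qquad \mathcal E_e(u)=\Big\langle\int_\Lambda\Delta_e(x,z)^2P(x,dz)\Big\rangle_u,$$
$$\delta_e(s,t)=\langle\gamma(\omega_t)\rangle_t-\langle\gamma(\omega_s)\rangle_s+2\epsilon(t-s).$$

**Lemma 7.** *Let $[s,t]$ lie in a block, with $1\le t-s\le h$, and put $\delta=\delta_e(s,t)$. Then*
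$$\int_s^t\mathcal E_e\,du\le\delta,\qquad\int_s^t\langle|\partial_u\gamma(\tilde\omega_u)|\rangle_u\,du\le\delta+2\sqrt{h\delta}.$$

*Proof.* For $\sigma,\sigma'\ge0$ and $\Delta=\gamma(\sigma')-\gamma(\sigma)$, direct calculation gives
$$\gamma'(\sigma)(\sigma'-\sigma)=\Delta+(1+\sigma')\Delta^2.$$
Use this in (4.3), with $\sigma=\tilde\omega(x)$ and $\sigma'=1_\Lambda(z)k_{L_u}(x,z)\omega(z)$. Since $|\gamma(k\omega)-\gamma(\omega)|\le1-k$ for $k\in[0,1]$, we obtain
$$\partial_u\gamma(\tilde\omega)\ge\int_\Lambda(\Delta_e+\Delta_e^2)\,P(x,dz)-\mathrm{err}.\tag{4.5}$$
Here $\mathrm{err}\ge0$, and $\langle\mathrm{err}\rangle\le CT^{-2}$ by Lemma 3, (4.2) and (4.4).

The term linear in $\Delta_e$ averages to zero, by (2.4). By (2.5),
$$\int_s^t\langle\partial_u\gamma(\tilde\omega)\rangle\,du\le\delta-\epsilon(t-s)+T^{-20}.$$
Since $\epsilon\ge1/T$ absorbs the errors, the first bound follows.

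By (4.5), the negative part of $\partial_u\gamma(\tilde\omega)$ has average at most $\sqrt{\mathcal E_e}+CT^{-2}$. Together with the last display and the first bound, this gives the second bound. ∎

Because $0\le\langle\gamma(\omega)\rangle\le1$, telescoping gives
$$\frac1T\int_T^{2T}\mathcal E_e\,dt\le CT^{\kappa-1},\qquad\frac1T\int_{T+h}^{2T}\delta_e(t-h,t)\,dt\le ChT^{\kappa-1}.\tag{4.6}$$

### The variances do not come from rare long steps

Define
$$\beta_{u,L}(\omega)=(\omega\wedge R)\big(1-2\xi_u\sqrt{\omega\wedge R}/L\big)_+.$$
This function is $1$-Lipschitz in $\omega\wedge R$, hence $(1+R)^2$-Lipschitz in $\gamma(\omega)$.

**Lemma 8.** *For $t\in[T+h,2T]$, $L\in[\xi_t/T,T\xi_t]$ and each $e$,*
$$\big\langle(\beta_{t,L}(\omega_t)-F^L_t)_+\big\rangle_t\le CR^2\sqrt{h\,\delta_e(t-h,t)}+T^{-5}.$$

*Proof.* We have $L_{t-h}\le L\le L_t$, so $L=L_s$ for some $s\in[t-h,t]$. Apply Lemma 6 to obtain $\tilde\omega$ on $[t-h,t]$, and $\tilde F$ for $F=F^L$ on $[s,t]$. Put
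$$Z^0=(\beta_{u,L}(\omega)-F)_+,\qquad Z=(\beta_{u,L}(\tilde\omega)-\tilde F)_+.$$
Then $\langle|Z-Z^0|\rangle\le2T^{-20}$. Also $Z^0_s=0$, because $F_s=\omega_s$.

Write $\beta_x=\beta_{u,L}(\omega(x))$. For $z\in\Lambda$,
$$F(z)\ge\beta_x-(1+R)^2|\Delta_e(x,z)|-Z^0(z).$$
By (4.2), the integral in (4.3) is therefore at least
$$\beta_x-\frac{\beta_x\xi_u\sqrt{F(x)}}L-R\,P(x,\Lambda^c)-\int_\Lambda\big[(1+R)^2|\Delta_e|+Z^0(z)\big]P(x,dz).$$

On $\{Z>0\}$ we have $0\le\tilde F<\tilde\omega\wedge R$, and the explicit time derivative of $\beta_{u,L}$ at $\tilde\omega$ equals $-(\tilde\omega\wedge R)^{3/2}\xi_u/L$. This derivative cancels the term $\beta_x\xi_u\sqrt F/L$, up to an error
$$CTR\big(|F-\tilde F|^{1/2}+|\omega-\tilde\omega|\big).$$
Consequently, for almost every $u$,
$$\partial_uZ\le-Z+\int_\Lambda Z^0(z)P(x,dz)+(1+R)^2\Big(|\partial_u\gamma(\tilde\omega)|+\int_\Lambda|\Delta_e|\,P(x,dz)\Big)+\mathrm{err},$$
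with $\mathrm{err}\geq0$ and $\langle\mathrm{err}\rangle\le T^{-7}$. This also holds almost everywhere on $\{Z=0\}$, where the left side vanishes.

By (2.4), the first two terms on the right have total average at most $2T^{-20}$. Integrate using (2.5) and Lemma 7. ∎

## 5. The feedback is rarely used

Let $\mathcal N$ be an $R^{-3}$-net of the unit sphere in $\mathbb R^D$, with at most $CR^{3D}$ points. Call $z\in\Lambda$ *regular* at time $t\in[T+h,2T]$ if the following hold.

- **(a)** $V(z)\le R$ and $p(z)\le1/R$.
- **(b)** $F^L_t(z,e)\ge\beta_{t,L}(\omega(z,e))-R^{-2}$ for all $e\in\mathcal N$ and all $L=2^j\xi_t$, $j\in\mathbb Z$, in $[\xi_t/T,T\xi_t]$.
- **(c)** With probability at least $1-c_1/4$, a sample $x$ from $P(z,\cdot)$ satisfies $x\in\Lambda$, $V(x)\le R$, and $|\Delta_e(z,x)|\le R^{-4}$ for all $e\in\mathcal N$.

Apply Markov's inequality to each condition. Lemma 3, Proposition 4, Lemma 8, (2.4) and (4.6) give
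$$\frac1T\int_{T+h}^{2T}\langle1_{\mathrm{irregular}}\rangle_t\,dt\le\frac CR+CR^{3D+8}h^2T^{(\kappa-1)/2}\le\frac CR.\tag{5.1}$$
The last step uses $R^{3D+9}\le T^{1/4}$.

Put $\lambda(x)=1\wedge\min_{|e|=1}\omega(x,e)$.

**Lemma 9.** *If $z$ is regular and $\lambda(z)\ge1/R$, then $\mathsf b(z)=0$.*

*Proof.* Write $\xi=\xi_t$ and $\omega_e=\omega(z,e)\in[1/R,R]$. Let $r=r(z,x)$, where $x$ has law $P(z,\cdot)$.

*Step 1: a step is often long in each given direction.* For $e\in\mathcal N$, put $\sigma_e=|e\cdot r|/(\xi\sqrt{\omega_e})$. In (b), choose $L=\ell\xi\sqrt{\omega_e}$ with $\ell\in[4,8]$. This gives $Ef_\ell(\sigma_e)\ge1/4$. By definition, $Ef_{\ell'}(\sigma_e)=1$ for $\ell'=t^2/\sqrt{\omega_e}\ge256$.

For $\sigma\ge256$ we have $f_\ell(\sigma)\le f_{\ell'}(\sigma)/16$. For $\sigma\le1/4$ we have $f_\ell(\sigma)\le1/16$. In between, $f_\ell(\sigma)\le2^{12}$. Hence $\Pr(\sigma_e\ge1/4)\ge2^{-15}$. Since $\Pr(|r|>L_t)\le R/T^4$,
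$$\Pr(\sigma_e\ge1/4,\ |r|\le L_t)\ge c_1.\tag{5.2}$$

*Step 2: comparison of covariances.* Define
$$\Omega_x=\xi^{-2}\int_{|r(x,y)|\le L_t}r(x,y)r(x,y)^{\mathsf T}P(x,dy).$$
By (5.2), $c_1\omega_e/16\le e\cdot\Omega_ze\le\omega_e$ for $e\in\mathcal N$. If $x$ is as in (c), then $e\cdot\Omega_xe\le\omega(x,e)\le2\omega_e$ on $\mathcal N$.

Both matrices have norm at most $R$. Passing from $\mathcal N$ to an arbitrary unit vector therefore changes their quadratic forms by at most $2R^{-2}$. It follows that $\Omega_z$ is positive definite and $\Omega_x\le C_2\Omega_z$.

*Step 3: a step is often long in many directions.* Put $n(r)=\xi^{-2}\,r\cdot\Omega_z^{-1}r$. Choose $e_1,\dots,e_D\in\mathcal N$ within $R^{-3}$ of an orthonormal eigenbasis of $\Omega_z$.

The vectors $\Omega_z^{1/2}e_i/\sqrt{\omega_{e_i}}$ have norms at most $1$ and mutual inner products $O(1/R)$. Hence $\sum_i\sigma_{e_i}^2\le2n(r)$. By (5.2), with probability at least $c_1/2$, at least $c_1D/2$ of the $\sigma_{e_i}$ are at least $1/4$.

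So with probability at least $c_1/4$, the point $x$ is as in (c) and $n=n(r)\ge c_1D/64$.

*Step 4: a separating half-space.* For such an $x$, let
$$v=\xi^{-2}\Omega_z^{-1}r(z,x),\qquad S_x=\{y:v\cdot r(z,y)\le n/2\}.$$
We have $v\cdot r(z,x)=n$ and $\xi^2\,v\cdot\Omega_zv=n$. On $S_x$ we have $v\cdot r(x,y)\le-n/2$. Chebyshev's inequality gives
$$P(z,S_x^c)\le4/n+R/T^4,\qquad P(x,S_x)\le4C_2/n+R/T^4.$$
By the choice of $D$, it follows that $P(z,S_x)-\eta^{-1}P(x,S_x)\ge1/2$. Therefore
$$\mathsf s(z)\ge c_1/8-p(z)/\eta\ge2c_0.\qquad∎$$

**Proposition 10.** *We have $\langle1\rangle_{t_*}\ge1-Cd^{-\kappa}$.*

*Proof.* Divide a block into intervals of length between $1$ and $2$. On each interval take $\tilde\omega$ from Lemma 6, and put $\tilde\lambda=1\wedge\min_e\tilde\omega$. For every $e$, the integral in (4.3) is at least
$$W(x)=\int_\Lambda(1-|r(x,z)|/L_u)_+\,\lambda(z)\,P(x,dz)\le1.$$
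Taking the minimum over $e$ in the integrated form of (4.3) gives $\partial_u\tilde\lambda\ge W-\tilde\lambda$.

By (2.4) and Lemma 3, $\langle W\rangle\ge\langle\lambda\rangle-CT^{-2}$. Now (2.5) and (4.4) give
$$\langle\lambda\rangle_{2T}\ge\langle\lambda\rangle_T-\frac CT-\epsilon\int_T^{2T}\langle\mathsf b\lambda\rangle_t\,dt.$$

After time $T+h$, Lemma 9 gives $\mathsf b\lambda\le1/R+1_{\mathrm{irregular}}$. By (5.1), the last term is at most $\epsilon(h+CT/R)\le CT^{-\kappa}$. These losses sum over all blocks to at most $Cd^{-\kappa}$.

At time $t_0$, the displacement $r$ is a standard Gaussian vector, so $\lambda\ge1-3t_0^{-4}$. Since $\lambda\le1$, the result follows. ∎

## 6. The total variation bound

**Proposition 11.** *For all sufficiently large $d$, we have $\|\mathbb P^0-\mathbb P\|_{TV}\le Cd^{-\kappa/4}$.*

*Proof.* Let $\bar{\mathbb E}$ denote expectation under $\mathbb P$, with an independent uniform point $x\in\Lambda$. Then $\bar{\mathbb E}[w_tM_tf]=\langle f\rangle_t$.

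When $z$ is revealed, the martingale $M=M(x)$ is multiplied by $1-a_{xz}$. Since $\sqrt{1-a}-1+a/2\ge-a^2/2$, the drift of $w\sqrt M$ is at least $-(p+\epsilon\mathsf b)w\sqrt M$.

We have $\int\epsilon\,\mathsf b\,w\,dt\le1$, and (2.5) gives $\int\langle\epsilon\mathsf b\rangle_t\,dt=1-\langle1\rangle_{t_*}$. By Cauchy–Schwarz and Propositions 4 and 10,
$$1-\bar{\mathbb E}\sqrt{M_{t_*}}\le\int_{t_0}^{t_*}\langle p\rangle_t^{1/2}dt+\big(1-\langle1\rangle_{t_*}\big)^{1/2}\le Cd^{-\kappa/2}.$$
As $\bar{\mathbb E}M_{t_*}=1$, this implies $\bar{\mathbb E}|M_{t_*}-1|\le Cd^{-\kappa/4}$.

Fix a ball $B$ centred at $0$. If $\Lambda$ is large enough, there is therefore an $x$ with $x+B\subset\Lambda$ for which the laws of the history under $\mathbb P^x$ and $\mathbb P$ are within $Cd^{-\kappa/4}$ in total variation.

Both processes have intensity at most $1$. So under either law, the probability that a point of $x+B$ remains unrevealed is at most $|B|e^{-(t_*-t_0)}$. By translation covariance, the laws of $X\cap B$ under $\mathbb P^0$ and $\mathbb P$ are within
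$$Cd^{-\kappa/4}+2|B|e^{-(t_*-t_0)}.$$
Let $t_*\to\infty$, and then let $B$ increase to $\mathbb C^d$. ∎

## 7. From non-singularity to equivalence

### Proof of Theorem 2

In this proof $d\geq 1$ is arbitrary.

*The Palm measures are equivalent.* Keep the exponential marks. Let $\mathcal G_n$ record the marked points with $|x|\le n$ and mark at most $n$. These $\sigma$-fields increase and generate the full $\sigma$-field.

Apply (2.1) with constant rates. The density of $\mathbb P^x$ with respect to $\mathbb P$ on $\mathcal G_n$ is the diagonal of a reproducing kernel:
$$M_n(x)=e^{-|x|^2}\sum_j|f_{n,j}(x)|^2,\qquad f_{n,j}\text{ entire}.$$

Let $\nu$ be the standard Gaussian measure on $\mathbb C^d$, and put $\mathbb S=\frac12\mathbb P+\frac12\int\mathbb P^y\,\nu(dy)$. On $\mathcal G_n$, the density of $\mathbb P^x$ with respect to $\mathbb S$ is
$$\ell_n(x)=\frac{2M_n(x)}{1+\int M_n\,d\nu}.$$
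By the sub-mean inequality, $\ell_n$ is bounded on compact sets by deterministic constants independent of $n$.

Apply martingale convergence on a countable dense set of $x$, and Montel's theorem to the corresponding sesqui-holomorphic kernels. Almost surely, $\ell_n$ converges locally uniformly to a real-analytic function $\ell$. For each $x$, we have $\ell(x)=d\mathbb P^x/d\mathbb S$.

A nonzero real-analytic function vanishes only on a null set. By Fubini's theorem, for almost every $x$, the measure $\mathbb P^x$ is equivalent to $\mathbb S$ restricted to $\{\ell\not\equiv0\}$. So for every $v$ there is an $x$ with $\mathbb P^x\sim\mathbb P^{x+v}$. Translation covariance gives this for every $x$.

*The dichotomy.* Drop the marks. The common measure class of the $\mathbb P^x$ is translation invariant. Hence so is the Lebesgue decomposition of $\mathbb P$ with respect to that class. By (F3), either $\mathbb P\perp\mathbb P^0$ or $\mathbb P\ll\mathbb P^0$.

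In the second case, choose a set $S$ of configurations with $\mathbb P(S)=1$ and $\mathbb P^0|_S\sim\mathbb P$. Then $\mathbb P^x|_S\sim\mathbb P$ for all $x$, and $S$ is translation invariant up to $\mathbb P^0$-null sets. Call a point $x\in X$ *removable* if $X-x\in S$.

The Campbell formula and $\mathbb P(S)=1$ give $\mathbb P^x(X+x\notin S)=0$ for almost every $x$. Since $\mathbb P^y\sim\mathbb P^x$, for such $x$ we have
$$\mathbb E\sum_{y\in X}1\{X-y+x\notin S\}=\int\mathbb P^y(X+x\notin S)\,dy=0.$$
The same sum therefore vanishes almost everywhere for $\mathbb P^x|_S\ll\mathbb P$. Integrating in $x$ gives
$$\mathbb E\sum_{x\ne y\in X}1\{X-x\in S,\ X-y\notin S\}=0.$$
So almost surely either all points are removable or none are.

The first event is translation invariant up to null sets. It has positive probability, because $\mathbb P^x(S)>0$. By (F3) it has probability one. Thus $\mathbb P^x(S)=1$ for almost every $x$, and so $\mathbb P^x\sim\mathbb P$ for every $x$. ∎

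### Proof of Theorem 1

For large $d$, Proposition 11 excludes singularity. Theorem 2 then gives part 1, with $c=\kappa/5$.

Equivalent point processes have equivalent reduced Campbell measures, hence equivalent reduced Palm measures at almost every point. By induction, $\mathbb P^{\{x_1,\dots,x_n\}}\sim\mathbb P$ for almost every $(x_1,\dots,x_n)$.

On the event $|X\cap B|=n$, the joint law of $(X\cap B,X\setminus B)$ is
$$\frac1{n!}\det[K(x_i,x_j)]\,dx_1\cdots dx_n\ \mathbb P^{\{x_1,\dots,x_n\}}(\,\cdot\,;\,X\cap B=\emptyset).$$
The determinant is positive for distinct points. So the joint law is equivalent to the product of the Poisson law on $B$ with $\mathbb P(\,\cdot\,;X\cap B=\emptyset)$. Disintegrating gives part 2. ∎
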